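\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\renewcommand{\labelenumi}{\textup{(\arabic{enumi})}}

\newcommand{\A}{\mathfrak A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\qcsp}{\mathsf{QCSP}}
\newcommand{\pp}{\mathrm{pp}}
\newcommand{\lel}{\mathrm{ll}}
\newcommand{\mi}{\mathrm{mi}}
\newcommand{\mx}{\mathrm{mx}}
\newcommand{\up}{{\uparrow}}
\newcommand{\Betw}{\mathrm{Betw}}
\newcommand{\Cycl}{\mathrm{Cycl}}
\newcommand{\Sep}{\mathrm{Sep}}
\newcommand{\step}[1]{\par\medskip\noindent\emph{#1}}

\title{A Complexity Classification Theorem for\\ Temporal Quantified Constraint Satisfaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

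\begin{document}
\maketitle

\begin{abstract}
We classify the complexity of quantified constraint satisfaction on temporal templates, that is, on the structures first-order definable in the ordered rationals. Each such problem is in P, NP-complete, coNP-complete or PSPACE-complete, and we determine which templates give which complexity. The tractable side rests on two new algorithms. One of them reduces a temporal sentence to polynomially many Boolean games, which we call \emph{level games}, and settles the open case of templates preserved by the operation mi.
\end{abstract}

\section{Introduction}

The quantified constraint satisfaction problem $\qcsp(\A)$ of a structure $\A$ asks whether a given \emph{positive Horn} sentence, one built from atoms by $\wedge$, $\exists$ and $\forall$, holds in $\A$. Without $\forall$ one has the constraint satisfaction problem (CSP). For both problems, the basic question is how the complexity depends on $\A$.

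Among infinite structures, two families have served as the main test cases. The \emph{equality templates} are the structures definable from equality alone. The much richer \emph{temporal templates} are those definable in $(\Q,<)$; they include the point algebra, Ord-Horn constraints, betweenness and AND/OR precedence constraints. Bodirsky and K\'ara~\cite{BK} classified the temporal CSPs. Chen and M\"uller~\cite{CM} proved an algebraic preservation theorem intended for the classification of QCSPs on $\aleph_0$-categorical structures such as these, and applied it to equality templates. For temporal templates, even the boundary of polynomial time has remained unknown.

In this paper, we give the full classification.

\begin{quote}
\emph{For every temporal template $\A$, the problem $\qcsp(\A)$ is in \textup{P}, \textup{NP}-complete, \textup{coNP}-complete or \textup{PSPACE}-complete.}
\end{quote}

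Theorem~\ref{main} says which case applies. Up to reversing the order, the tractable templates are those preserved by one of the operations min, mi and mx, and those with what we call a guarded definition. The NP-complete cases are all equality templates. The coNP-complete cases are the remaining templates that are preserved by the operation ll and cannot define certain relations of arity at most four.

The proof has four parts. Sections~\ref{sec:level} and~\ref{sec:guard} give the algorithms, and Section~\ref{sec:hard} gives the reductions. Sections~\ref{sec:ll} and~\ref{sec:conp} show that, on templates preserved by ll, these reductions are the only obstacles to membership in P and in coNP. Section~\ref{sec:noorder} treats templates with a constant polymorphism, whose CSP is trivial but whose QCSP need not be.

\paragraph{Related work.}
The classification of equality templates is due to Bodirsky and Chen~\cite{BC}, with a second proof in~\cite{CM}, and was completed by Zhuk, Martin and Wrona~\cite{ZMW}. Charatonik and Wrona~\cite{CW1,CW2} classified the positive temporal templates. Tractability was shown for Guarded Ord-Horn templates by Chen and Wrona~\cite{ChW}, and for min and mx by Bodirsky, Chen and Wrona~\cite{BCW}. The closest results to ours separate tractable from hard problems within subfamilies: Wrona~\cite{W} did so for dually closed templates, and Rydval, Semani\v sinov\'a and Wrona~\cite{RSW} for Ord-Horn templates. Neither determines the exact complexity of all the hard cases, and mi is left open in~\cite{BCW,RSW}. A coNP-complete example due to Zhuk is reported in~\cite{RSW}. On finite structures, at least seven complexity classes occur~\cite{Z}.

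We borrow several ideas. Our Boolean relations are variants of the min-sets of~\cite{BK}, and our guards extend those of~\cite{ChW}. The first two lemmas of Section~\ref{sec:ll} recast the known description of relations preserved by ll (see~\cite{Book}). Encoding a formula by a path of conditional edges follows~\cite{BC,ZMW,Z}, and the use of the relation $M^+$ for this purpose follows~\cite{RSW}.

\section{Preliminaries from constraint satisfaction}

Atoms include equalities and $\bot$. We write $[\A]$ for the set of relations that are positive Horn definable in $\A$, and say that $\A$ \emph{defines} them. Adding finitely many of them to $\A$ does not change the complexity of $\qcsp(\A)$, and they are preserved by the surjective polymorphisms of $\A$~\cite{CM}.

Instances are prenex sentences $\Phi=Q_1x_1\cdots Q_nx_n\,\varphi$. We call $\varphi$ the \emph{matrix} and its conjuncts \emph{constraints}. The words \emph{earlier} and \emph{later} refer to the prefix. The $k$th \emph{suffix relation} is defined by $Q_{k+1}x_{k+1}\cdots Q_nx_n\,\varphi$. We view $\Phi$ as a game between Existential (she) and Universal (he), so that the suffix relations consist of her winning positions. A value is \emph{fresh} if it differs from those already assigned.

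A Boolean QCSP is in P if its relations are preserved by $\wedge$, by $\vee$ or by $x\oplus y\oplus z$, and quantified 1-in-3 satisfiability is PSPACE-complete (see~\cite{Chen}).

\section{Preliminaries on temporal templates}

\paragraph{Tuples.}
A \emph{template} is a structure on $\Q$ with finitely many relations, each first-order definable in $(\Q,<)$. Membership in such a relation depends only on the order type of a tuple, so $\qcsp(\A)$ is in PSPACE. We move tuples by automorphisms of $(\Q,<)$ freely. The \emph{dual} of a relation, template or operation is obtained by reversing the order.

We regard tuples as assignments to variables. The \emph{levels} of $t$ are the classes of its kernel $\ker t$, and $t\up X$ is the set of variables with larger values than the level $X$. A class is \emph{nontrivial} if it has at least two elements. A tuple $t'$ \emph{refines} $t$ if $t(x)<t(y)$ implies $t'(x)<t'(y)$. A relation is \emph{open} if it is closed under refinement.

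A relation $R$ \emph{realizes} a condition if some tuple in $R$ satisfies it, and \emph{implies} it if all do. Inequalities between sets of variables are meant for all pairs; thus $R$ realizes $q<\emptyset$ exactly when $R\ne\emptyset$. For an equivalence relation $E$, the relation $R[E]$ arises by identifying the variables in each class, and each class is then treated as one variable. We also write $R[X]$, $R[U,V]$ and $R[x=y]$, displaying only what is identified.

\paragraph{Operations.}
Each of the following binary operations from~\cite{BK} orders the pairs $(x,y)$ by the lexicographic order of the given keys.
\begin{center}
\begin{tabular}{ll}
$x\otimes y$ & $(x,y)$\\
$\pp(x,y)$ & $(0,x)$ if $x\le0$, and $(1,y)$ otherwise\\
$\lel(x,y)$ & $(0,x,y)$ if $x\le 0$, and $(1,y,x)$ otherwise\\
$\mi(x,y)$ & $(\min(x,y),e)$, where $e=0,1,2$ according as $x=y$, $x>y$, $x<y$\\
$\mx(x,y)$ & $(\min(x,y),e)$, where $e=1$ if $x=y$, and $e=0$ otherwise
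\end{tabular}
\end{center}
The keys of $\otimes$ and ll form dense orders without endpoints, so we take these two operations to be bijections. A relation preserved by ll is preserved by $\otimes$. A relation preserved by min, mi or mx is preserved by pp~\cite{BK}. Since $\otimes$ is surjective, induction on the prefix gives the following.

\begin{lem}\label{product}
Suppose that $s\otimes t$ satisfies $\chi$ whenever $s$ satisfies $\varphi$ and $t$ satisfies $\psi$. Then the same holds for the suffix relations of $\varphi,\psi,\chi$ under a common prefix. In particular, the suffix relations of an open matrix are open. \qed
\end{lem}

\paragraph{Known classifications.}
We use these ternary relations:
\[
\begin{array}{lll}
D:\ x=y\vee y=z,\qquad & M^+:\ x=y\to x\ge z,\qquad & N^+:\ x=y\to x>z,\\
I:\ x=y\to y=z, & M^-:\ x=y\to x\le z, & N^-:\ x=y\to x<z.
\end{array}
\]
Further, $\Betw(x,y,z)$ says that $y$ is strictly between $x$ and $z$, and $\Cycl(x,y,z)$ says that a cyclic shift of $(x,y,z)$ is strictly increasing. The relation $\Sep(x,w,y,z)$ says that the four values are distinct and exactly one of $x,w$ is between $y$ and $z$. Finally, $T_3$ is $(x=y<z)\vee(x=z<y)$, and Dis is $(x=y\ne z)\vee(x\ne y=z)$.

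\begin{thm}[{\cite[Theorem 50 and its proof]{BK}, \cite{BK2}}]\label{BK}
A template defines one of $\Betw$, $\Cycl$, $\Sep$, $T_3$, the dual of $T_3$ and $\mathrm{Dis}$, or else it is preserved by a constant operation, by one of $\min,\mi,\mx,\lel$, or by one of their duals. The CSP of a template preserved by $\lel$ is in \textup P.
\end{thm}

A template is \emph{positive} if its relations can be written using $\le,\wedge,\vee$ and $\bot$. Equivalently, they are closed under merging adjacent levels. A \emph{negative clause} is a possibly empty disjunction of disequalities. An equality template is \emph{negative} if its relations are conjunctions of equalities and negative clauses.

\begin{thm}[\cite{BC,CM,ZMW}]\label{eq}
Let $\A$ be an equality template that is not negative. If $\A$ is positive, then $D\in[\A]$ and $\qcsp(\A)$ is \textup{NP}-complete. Otherwise $I\in[\A]$ and $\qcsp(\A)$ is \textup{PSPACE}-complete.
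\end{thm}

\begin{thm}[\cite{CW1,CW2}]\label{pos}
If $\A$ is positive, is not an equality template, and is preserved by neither $\min$ nor $\max$, then $\qcsp(\A)$ is \textup{PSPACE}-complete.
\end{thm}

\section{Level games}\label{sec:level}

In this section, we show that a sentence whose constraints are preserved by pp can be evaluated one level at a time. Let $R^*$ be the set of tuples $t$ such that $R[X]$ realizes $X<t\up X$ for every level $X$ of $t$. Clearly $R\subseteq R^*$.

\begin{lem}\label{hull}
The relation $R^*$ is preserved by $\pp$, and $R$ is preserved by $\pp$ if and only if $R=R^*$. If $R$ is preserved by $\otimes$, then $R^*$ is preserved by $\otimes$ and by $\mi$.
\end{lem}

\begin{proof}
Call the pairs $(X,t\up X)$ the patterns of $t$. Each pattern of $\pp(s,t)$ is contained componentwise in a pattern of $s$ or $t$, so pp preserves $R^*$.

Suppose that pp preserves $R$, and let $t\in R^*$. Assume that $s\in R$ begins with the lowest $j$ levels of $t$, in the same order. Shift $s$ so that exactly these are nonpositive, and let $r\in R$ witness the pattern of the next level. Then $\pp(s,r)$ begins with the lowest $j+1$ levels of $t$. By induction, $t\in R$.

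A level of $s\otimes t$ is the intersection of a level of $s$ and a level of $t$. If $s',t'$ witness the patterns of these two, then $s'\otimes t'$ witnesses its pattern. Finally, each pattern of $\mi(s,t)$ is contained in one of $s\otimes t$, $t$ or $s$, according as $e=0,1,2$.
\end{proof}

Fix a sentence $\Phi$ whose constraints are preserved by pp.

\begin{defi}
Let $v$ be a variable, and let $L$ be a set of variables containing neither $v$ nor a later universal variable. The \emph{level game} for $v$ over $L$ assigns bits to the variables outside $L$. Those before $v$ get $0$, and $v$ gets $1$. The later ones are played as in $\Phi$.

For a constraint $C$, let $X$ and $G$ be the sets of its variables that get $1$ and $0$. The play \emph{passes} $C$ if $X=\emptyset$ or $C[X]$ realizes $X<G$. We call $v$ \emph{safe over} $L$ if Existential can make the play pass all constraints.

The pair $(v,L)$ is an \emph{obstruction} if $v$ and all later existential variables outside $L$ are unsafe over $L$ and, in case $v$ is existential, $L$ contains all earlier variables.
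\end{defi}

The bit $1$ stands for ``equal to $v$'' and the bit $0$ for ``above $v$''. The set $L$ holds the variables that Existential can keep below $v$.

For each $v$ we compute a set $L_v$. Start with the \emph{base}, which consists of all earlier variables if $v$ is existential, and is empty otherwise. As long as some existential variable later than $v$ is safe over the current set, add it.

\begin{thm}\label{level}
If $\Phi$ has an obstruction, then it is false. If every $v$ is safe over $L_v$, then $\Phi$ is true. Hence $\Phi$ is false if and only if some $(v,L_v)$ is an obstruction.
\end{thm}

\begin{proof}
Let $(v,L)$ be an obstruction. If $v$ is universal, Universal plays it below all earlier values. He maintains a \emph{target} $w$, initially $v$, which is unsafe over $L$ and lies strictly below all earlier variables outside $L$. He follows a winning strategy in the level game for $w$, reading and playing values equal to $w$ as $1$ and larger values as $0$. If Existential plays a variable outside $L$ below $w$, that variable qualifies as the new target. The level game of the last target fails some constraint $C$. The actual assignment is then constant on $X$ and satisfies $X<G$, so it violates $C$.

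Now suppose that every $v$ is safe over $L_v$. When a value $c$ is first played, say for the variable $v$, Existential attaches to it a set $L(c)$ over which $v$ is safe. This set is listed as a base of variables already played, followed by existential variables, each safe over the part of the list preceding it. She also starts a play of the level game for $v$ over $L(c)$, in which she follows a winning strategy. She maintains the following for all values $c$ and variables $z$ played so far.
\begin{quote}
If $z\in L(c)$, then $z<c$. If $z\ge c$, then the bit of $z$ at $c$ is $1$ exactly when $z=c$.
\end{quote}

If Universal plays $z=d$, she enters $1$ in the game at $d$ and $0$ in the others. If $d$ is fresh, she sets $L(d)=L_z$.

Suppose that $z$ is existential. A value $c$ \emph{claims} $z$ if $z\in L(c)$ or her strategy at $c$ gives $z$ the bit $1$. If no value claims $z$, she plays a new largest value $d$ and sets $L(d)=L_z$. Otherwise let $c$ be the least value claiming $z$. If $z\notin L(c)$, she plays $c$. If $z\in L(c)$, she plays a fresh $d$ immediately below $c$, and lets $L(d)$ be the part of the list $L(c)$ preceding $z$. The played members of $L(d)$ are below $c$, and hence below $d$. So the invariant is kept in every case.

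At the end, consider a constraint $C$ and a level $X$, of value $c$, in the assignment to its variables. At $c$, the variables of $X$ have bit $1$ and those above $X$ have bit $0$. This play passes $C$. So the assignment is in $C^*$, which equals $C$ by Lemma~\ref{hull}.
\end{proof}

\begin{cor}\label{mi}
If $\A$ is preserved by $\min$, $\mi$ or $\mx$, then $\qcsp(\A)$ is in \textup P.
\end{cor}

\begin{proof}
The level games are Boolean QCSP instances over a fixed finite set of relations. Take two nonzero assignments passing a constraint, and shift their witnesses so that the variables with bit $1$ have value $0$. Applying min, mi or mx shows that their disjunction, conjunction or sum modulo 2, respectively, passes too. So safety is decidable in polynomial time, and Theorem~\ref{level} applies.
\end{proof}

\section{Guarded templates}\label{sec:guard}

In this section, we present the second algorithm. For disjoint nonempty sets of variables, the \emph{root clause} $(X;Z)$ says ``if $X$ is constant, then $X>\min Z$''. The \emph{pair clause} $(U,V)$ says ``if $U$ and $V$ are each constant, then $U<V$''. Root, pair and negative clauses are open. A root clause $C$ satisfies $C=C^*$, so it is preserved by mi by Lemma~\ref{hull}.

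\begin{defi}
A \emph{guard} on $(v,Z)$, where $Z\neq\emptyset$, is a formula
\[
v>\min Z\ \vee\ \Big(\bigwedge_{z\in Z}v=z\ \wedge\ \psi\Big).
\]
A formula is \emph{root-guarded} if it is a possibly empty conjunction of negative clauses, root clauses, and guards whose $\psi$ is root-guarded. \emph{Pair-guarded} formulas are defined likewise, with pair clauses in place of root clauses and with $|Z|=1$ in all guards. A template is \emph{guarded} if all its relations are root-guarded or all are pair-guarded.
\end{defi}

An equality is a conjunction of two guards. Pair-guarded templates are Guarded Ord-Horn, and their QCSP is in P~\cite{ChW}.

\begin{exa}
The template with the relations $x>\min(y,z)$ and $x\ne y\vee u\ne v$ is root-guarded. It is not Ord-Horn, and is preserved by neither pp nor its dual.
\end{exa}

\begin{lem}\label{strict}
Suppose that $\varphi$ implies an open formula $\omega$ and guards on the pairs $(v_i,Z_i)$, and that $\sigma=\bigwedge_i v_i>\min Z_i$ is satisfiable. If a sentence $\bar Q\bar x\,\varphi$ is true, then so is $\bar Q\bar x\,(\sigma\wedge\omega)$.
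\end{lem}

\begin{proof}
If $s$ satisfies $\varphi$ and $t$ satisfies $\sigma$, then $s\otimes t$ satisfies $\sigma\wedge\omega$. By Lemma~\ref{product} it suffices to prove $\bar Q\bar x\,\sigma$. Let $R_k$ and $S_k$ be the suffix relations of $\varphi$ and $\sigma$. All $R_k$ are nonempty, and we show by downward induction that all $S_k$ are.

Only universal steps need an argument. Take $b\in R_k$ and $(s,c)\in S_{k+1}$. By Lemma~\ref{product}, $(b,d)\otimes(s,c)\in S_{k+1}$ for all $d$. So $S_{k+1}$ contains a tuple $(a,e)$ with $e$ above all of $a$, and also a tuple whose last entry is strictly least. Given $d\in\Q$, we may take $e\ge d$ and move the second tuple to $(a',d)$ with $a'\ge a$. The surjective operation min preserves $\sigma$, and hence $S_{k+1}$. Thus $(a,d)\in S_{k+1}$ for all $d$.
\end{proof}

\begin{thm}\label{guarded}
If $\A$ is guarded, then $\qcsp(\A)$ is in \textup P.
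\end{thm}

\begin{proof}
Let the matrix be root-guarded, and consider its outermost guards. Delete $v$ from $Z$ wherever it occurs there, and replace the guard by its $\psi$ if $Z$ becomes empty. Starting with the set $S$ of all variables, repeatedly remove a variable $v$ that has no guard with $Z\subseteq S$.

Suppose that this stops with $S\ne\emptyset$. For each $v\in S$ choose such a guard and draw arcs from $v$ to $Z$. Let $S'$ be a sink strong component; it has at least two elements. In any solution, a variable that is least within $S'$ equals its successors, so $S'$ is constant. Reject if a variable of $S'$ other than the earliest is universal. Otherwise replace all of $S'$ by its earliest variable and start again.

If $S$ becomes empty, the order of removal satisfies the formula $\sigma$ of Lemma~\ref{strict}. So the sentence is equivalent to one with only root and negative clauses. A negative clause holds of $s\otimes t$ if it holds of $s$ or of $t$, and root clauses are open. By Lemma~\ref{product}, we may therefore evaluate the conjunction of the root clauses and each negative clause separately. Corollary~\ref{mi} handles the former, and each of the latter has a bounded number of variables.
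\end{proof}

\section{Hardness}\label{sec:hard}

In this section, we collect the reductions. For PSPACE-hardness we start from a quantified Boolean formula $\Theta=\forall q_1\exists p_1\cdots\forall q_n\exists p_n\,\theta$ with $\theta$ in 3-CNF, and build a sentence that is true exactly when $\Theta$ is false. An assignment to $q_1,p_1,\dots,q_k,p_k$ is \emph{refuting} if it makes the rest of $\Theta$ false.

\begin{defi}
A relation $S(x,y,u,v)$ is a \emph{switch} if it agrees with $x=y\to u<v$ on all tuples with $x<\{u,v\}$, or on all tuples with $\{u,v\}<x$. It is a \emph{weak switch} if this holds with $\{x,y\}$ in place of $x$ in the two side conditions.
\end{defi}

\begin{prop}\label{switch}
Let ${<}\in[\A]$. If $\A$ defines a weak switch, then $\qcsp(\A)$ is \textup{coNP}-hard. If $\A$ defines a switch, then $\qcsp(\A)$ is \textup{PSPACE}-hard.
\end{prop}

\begin{proof}
Both sentences begin with $\exists a\exists b$ and require $a<b$. The Boolean variables become universal variables. A literal $p$ is \emph{active} if $p=a$, and $\neg p$ is active if $p=b$. The \emph{chain} of a CNF with $m$ clauses has existential variables $u_0,\dots,u_m$, and says that $u_{j-1}<u_j$ if a literal of the $j$th clause is active. Using $<$, we confine the existential variables other than $a,b$ to the side on which $S$ expresses such implications.

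For a weak switch, quantify the chain last and add $u_m<u_0$. The sentence is true exactly when the CNF is unsatisfiable.

For a switch, continue the prefix by $\exists\ell_0\exists r_0$, the rounds $\exists m_k\forall q_k\forall p_k\exists\ell_k\exists r_k$ for $1\le k\le n$, and the chain of $\theta$. Require $r_0<\ell_0$, $u_0=\ell_n$, $u_m=r_n$ and
\[
q_k=a\to(\ell_{k-1}<\ell_k\wedge r_k<m_k),\qquad q_k=b\to(m_k<\ell_k\wedge r_k<r_{k-1}).
\]
If $\Theta$ is true, Universal plays $q_k=a$ when $m_k<\ell_{k-1}$, and $q_k=b$ otherwise. This keeps $r_k<\ell_k$. He chooses the $p_k$ so that $\theta$ holds, and then the chain fails.

If $\Theta$ is false, read $a$ as true and all other values as false. Existential maintains that $\ell_k<r_k$ or the assignment is refuting. If $\ell_{k-1}<r_{k-1}$, she puts $m_k$ between them and can then obtain $\ell_k<r_k$. Otherwise some truth value of $q_k$ keeps the assignment refuting for both values of $p_k$. She plays $m_k<r_{k-1}$ if this value is true, and $m_k>\ell_{k-1}$ if it is false. Should Universal choose the other value, she obtains $\ell_k<r_k$. At the end she can satisfy the chain.
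\end{proof}

Note that $M^+(x,x,z)$ defines $x\ge z$. Let $f$ be a monotone CNF with $m$ clauses in atoms $y=c$, for a fixed variable $c$. Then $M^+$ defines $f\to z\le c$ by an existential formula of linear size. Namely, take $c=w_0\le\dots\le w_m$ and $z\le w_m$, and add $M^+(w_{j-1},y,w_j)$ for each $y$ in the $j$th clause. If $f$ holds, all $w_j$ equal $c$. Otherwise they can take one large value from the first false clause on.

\begin{prop}\label{Mhard}
Let ${<},M^+\in[\A]$.
\begin{enumerate}
\item If $\A$ is not preserved by $\pp$, then $\qcsp(\A)$ is \textup{coNP}-hard.
\item If $N^-\in[\A]$, then $\qcsp(\A)$ is \textup{PSPACE}-hard.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Take a relation $R$ of $\A$ and $r\in R^*\setminus R$. For each level of $r$, some $z\in R$ agrees with $r$ on that level and satisfies $z\ge r$ componentwise. To see this, move a witness so that its lower values lie just below the level and its higher values are large. Choose a minimal set of levels on which no $z\in R$ with $z\ge r$ agrees with $r$. It contains two distinct levels $X,Y$, say of values $c,d$.

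Quantify $r$ existentially, fixing its order type, then a tuple $\bar y$ universally, and then $z$ existentially. Require $z\in R$, $z\ge r$, and agreement with $r$ on the other chosen levels. Add $f\to z(x)\le c$ for $x\in X$ and $g\to z(x)\le d$ for $x\in Y$, where $f$ and $g$ are monotone CNFs in the atoms $y_i=c$ and $y_i=d$, respectively. The sentence is false exactly when some $\bar y$ satisfies both $f$ and $g$. This is the NP-complete satisfiability problem for CNFs whose clauses are all-positive or all-negative.

(2) Let $f,g$ be monotone CNFs in atoms $y=\ell$ and $y=r$, respectively. We can express $f\wedge g\to\ell<r$ by
\[
\exists z\exists z'\,\big(\ell\le z\wedge(f\to z\le\ell)\wedge N^-(\ell,z,z')\wedge(g\to z'\le r)\big).
\]
Let $\Lambda_k$ consist of the literals over $q_1,p_1,\dots,q_k,p_k$ and a complementary pair $\top,\neg\top$. The sentence has rounds $k=0,\dots,n$. In round $k$, Existential plays $r_k<\ell_k$, and then Universal plays $y_{k,\lambda}$ for all $\lambda\in\Lambda_k$. For $i\le k$ put
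\begin{align*}
A_i^k&=\{\lambda\in\Lambda_k: y_{h,\lambda}=\ell_i\text{ whenever }i\le h\le k\text{ and }\lambda\in\Lambda_h\},\\
B_i^k&=\{\lambda\in\Lambda_k: y_{h,\neg\lambda}=r_i\text{ whenever }i\le h\le k\text{ and }\lambda\in\Lambda_h\}.
\end{align*}
Call $\ell_i$ \emph{live} at $k$ if $A_i^k$ meets every complementary pair and contains $\top$, $q_i$ and $\neg q_{i+1},\dots,\neg q_k$. Call $r_i$ live at $k$ if $B_i^k$ meets every complementary pair and contains $\top$, $\neg q_i$ and $q_{i+1},\dots,q_k$. For $i=0$ the literal of $q_i$ is omitted. For all $i,j$ we require:
\begin{quote}
if $\ell_i$ and $r_j$ are live at $n$ and $A_i^n$ meets every clause of $\theta$, then $\ell_i<r_j$.
\end{quote}
The hypothesis has the form $f\wedge g$ with $f,g$ of polynomial size.

Suppose that $\Theta$ is true. Universal keeps a pair $(\ell,r)$ with $r<\ell$, initially $(\ell_0,r_0)$. In round $k\ge1$ we have $r_k<\ell$ or $r<\ell_k$. Accordingly he passes to $(\ell,r_k)$ and makes $q_k$ false, or to $(\ell_k,r)$ and makes $q_k$ true. He chooses $p_k$ by a winning strategy for $\Theta$. In each round he plays $y_{k,\lambda}=\ell$ for true $\lambda$ and $y_{k,\lambda}=r$ for false $\lambda$, using the current pair. His final pair violates its constraint.

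Suppose that $\Theta$ is false. Existential plays pairwise distinct values. Because of $\top$, at most one $\ell_i$ and at most one $r_j$ is live at $k$. If both exist, no literal in $A_i^k$ has its complement in $B_j^k$, so these sets are one and the same truth assignment. She maintains that in this case $\ell_i<r_j$ or the assignment is refuting. This holds for $k=0$, and for $k=n$ it gives all constraints.

Let $\ell,r$ be the variables live at $k-1$, where they exist. A live pair at $k$ can only be $(\ell,r_k)$ with $q_k$ false, or $(\ell_k,r)$ with $q_k$ true. If $\ell<r$ or one of them is missing, she plays $\ell<r_k<\ell_k<r$, ignoring missing terms. Otherwise their assignment is refuting, and the assignment of any new live pair extends it. Some value of $q_k$ keeps it refuting for both values of $p_k$. She plays $\ell_k<r$ if this value is false, and $\ell<r_k$ if it is true. This preserves the invariant.
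\end{proof}

\begin{prop}\label{six}
Each of the six relations in Theorem~\ref{BK} has a \textup{PSPACE}-hard QCSP.
\end{prop}

\begin{proof}
For Dis this follows from Theorem~\ref{eq}.

\step{The relation $T_3$ and its dual.} Projections of $T_3$ give $\le$ and $\ne$. Fix an outermost existential variable $c$, and call a value $z\ge c$ true if $z=c$. Then $T_3(c,z,z')$ is negation, and double negation gives a copy that is constrained only in its truth value. On such copies, $\exists w\,(T_3(c,z_1,w)\wedge T_3(w,z_2,z_3))$ expresses 1-in-3. A universal Boolean variable $z$ is simulated by $\forall y\exists z\exists z'$ with $T_3(c,z,z')\wedge z\ne y\wedge y\le z'$. Indeed, $y=c$ makes $z$ false, $y>c$ makes it true, and $y<c$ leaves the choice to Existential.

\step{The relation $\Betw$.} The formula
\[
\exists p\exists q\,(\Betw(p,a,b)\wedge\Betw(a,b,q)\wedge\Betw(p,x,y)\wedge\Betw(x,y,q))
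\]
says that $(a,b)$ and $(x,y)$ are strictly ordered in the same way. With $a,b$ quantified outermost it gives $<$ up to duality, so we may use $<$. Adding $u<a$, $b<v$, $u'<y$, $x<v'$ to a new copy and projecting defines $u<v\vee u'<v'$. Hence we obtain the switch
\[
\exists w\,((x<y\vee u<w)\wedge(y<x\vee w<v)).
\]

\step{The relation $\Cycl$.} Fix an outermost existential variable $\infty$, and keep the other existential variables distinct from it. Write $x<y$ for the dense order $\Cycl(\infty,x,y)$. The projection of
\[
\Cycl(x,y,z)\wedge\Cycl(x',y',z')\wedge y'<x\wedge y<x'\wedge u<y\wedge z<v\wedge u'<y'\wedge z'<v'
\]
is $u<v\vee u'<v'$. For, we cannot have both $x<y$ and $x'<y'$, and $y<x$ forces $y<z$. Conversely, if $u<v$, take $u<y<z<v$, a small $z'$, and large $x'<y'<x$. Now
\[
\exists p\exists q\,(\Cycl(p,y,q)\wedge(q<x\vee u<v)\wedge(x<p\vee u<v))
\]
expresses $x=y\to u<v$, even when $y=\infty$. The reduction of Proposition~\ref{switch} applies, since its universal variables occur only in the position of $y$.

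\step{The relation $\Sep$.} The formula $\exists w\,(\Sep(x,w,y,z)\wedge\Sep(x',w,y,z))$ says that $(x,y,z)$ and $(x',y,z)$ have the same cyclic orientation. Composing boundedly many such moves, in all three coordinates, defines equal orientation of two triples. Fixing one triple outermost gives $\Cycl$ up to duality.
\end{proof}

\section{Relations preserved by ll}\label{sec:ll}

In this section, we study when a template preserved by ll defines the relations used above. The first two lemmas concern a nonempty relation $R$ preserved by ll.

\begin{lem}[Stacking]\label{stack}
Let $L_1,P_1,\dots,L_k,P_k$ be sets of variables with $P_i\supseteq L_{i+1}\cup P_{i+1}$. If $R$ realizes $q<P_i$ for each $i$ and $q\in L_i$, then it realizes all conditions $L_i<P_i$ simultaneously. Consequently, $t\in R$ if and only if $R[\ker t]$ realizes $X<t\up X$ for every level $X$ of $t$.
\end{lem}

\begin{proof}
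Add the conditions $q<P_i$ one at a time, in order of $i$. Let $s$ satisfy those added so far, and let $r$ satisfy the next. Shift $s$ so that exactly the variables strictly below $P_i$ are nonpositive. These include all variables $q$ treated before, so $\lel(s,r)$ satisfies the old conditions. It also satisfies the new one.
\end{proof}

A \emph{circuit} of $R$ is a pair $(v,Z)$ with $v\notin Z$, where $Z$ is minimal such that $R$ does not realize $v<Z$.

\begin{lem}\label{circuit}
Let $(v,Z)$ be a circuit, and let $C$ be the projection of $R$ to $\{v\}\cup Z$.
\begin{enumerate}
\item Each tuple in $C$ is constant or satisfies $v>\min Z$.
\item If $|Z|\ge2$, then $C$ has a nonconstant tuple, and $C$ and $<$ define $v>\min(x,y)$.
\item If $C$ has a nonconstant tuple, then it defines $\le$ or $<$, according as it does or does not contain the constant tuples.
\end{enumerate}
\end{lem}

\begin{proof}
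If $t\in C$ has $v\le Z$ and $v<z$, take $s\in C$ with $v<Z\setminus\{z\}$. Then $t\otimes s$ has $v<Z$, a contradiction. This proves (1). Statement (3) is clear for $|Z|=1$.

Let $Z=\{z_1,\dots,z_k\}$ with $k\ge2$. By minimality and (1), $C$ realizes $z<v<Z\setminus\{z\}$ for each $z\in Z$. By stacking, it contains every injective tuple in which $v$ is not least. For (2), add $x<z_1$ and $y<\{z_2,\dots,z_k\}$, and project. For (3), intersect $C$ with its copies in which $v$ is exchanged with $z_i$, for $i\ge2$. In the nonconstant tuples that remain, $z_1$ is strictly least. Project to $(z_1,v)$.
\end{proof}

\emph{Until the end of Section~\ref{sec:conp}, the template $\A$ is preserved by $\lel$ and has the relation $<$, and $R$ denotes a relation in $[\A]$.}

Call $\A$ \emph{convex} if all circuits of relations in $[\A]$ have $|Z|=1$. Then a nonempty $R$ realizes $q<P$ as soon as it realizes $q<p$ for each $p\in P$. So, once its implied equalities are identified, $R$ contains every linear extension of the order it implies. By Lemma~\ref{stack}, every $R$ is then Ord-Horn: it is a conjunction of negative clauses, each possibly with one further disjunct $p\le q$. Such clauses are preserved by the dual of ll. Hence the dual of a convex template is convex and satisfies our assumptions, and we may argue by duality.

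\begin{lem}\label{extract}
Suppose that $R[x=y]$ is nonempty and does not realize $q<P$. Let $S(x,y,u,v)$ be the projection of $R\wedge u<P\wedge q<v$. Then $S(x,x,u,v)$ implies $u<v$. It holds for all $u<v<x$ if $R[x=y]$ realizes $q<x$, and for all $x<u<v$ if $R[x=y]$ realizes $x<P$.
\end{lem}

\begin{proof}
If $x=y$, then $u<\min P\le q<v$. For the converses, take the realizing tuple and move all its values below $x$, respectively above $x$, into the interval $(u,v)$.
\end{proof}

\begin{lem}\label{trigger}
Let $R[x=y]$ be nonempty.
\begin{enumerate}
\item If $R$ realizes $q<x<y$ and $q<y<x$, but $R[x=y]$ does not realize $q<x$, then $N^-\in[\A]$.
\item If $R$ realizes $x<y<P$ and $y<x<P$, and $R[x=y]$ realizes $x\le P$ but not $x<P$, then $M^+\in[\A]$ or $I\in[\A]$.
\item If $N^-\in[\A]$ and $\A$ is not convex, then $\A$ defines a switch.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), project $R\wedge q<z$ to $(x,y,z)$. For (3), use Lemma~\ref{circuit}(2) to form $\exists w\,(N^-(x,y,w)\wedge v>\min(u,w))$.

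For (2), take a circuit $(x,Z)$ of $R[x=y]$ with $Z\subseteq P$. By Lemma~\ref{circuit}(1), some tuple is constant on $\{x,y\}\cup Z$. If ${\le}\in[\A]$, the projection of $R\wedge z\le Z$ to $(x,y,z)$ is $M^+$. Otherwise Lemma~\ref{circuit} shows that $Z=\{z\}$ and that $R[x=y]$ implies $z=x$. The projection $T$ of $R$ to $(x,y,z)$ contains constant and injective tuples. By Lemma~\ref{circuit}(3) it has no circuit, so it contains all injective tuples. Then $\exists p\exists q\,(T(x,y,p)\wedge T(x,y,q)\wedge T(p,q,z))$ defines $I$.
\end{proof}

\begin{defi}
A template is \emph{tame} if its expansion by $<$ defines no switch, does not define $I$, and defines neither both of $M^+,N^-$ nor both of $M^-,N^+$. A tame template is \emph{plain} if this expansion defines neither $M^+$ nor $M^-$.
\end{defi}

Both notions are self-dual. By Lemma~\ref{trigger}(3), a tame $\A$ is convex or does not define $N^-$. Since $M^-$ and $<$ define $N^-$, a tame $\A$ defining $M^-$ is convex. So, up to duality, \emph{a tame $\A$ is plain or defines $M^+$}.

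\begin{prop}\label{structure}
If $\A$ is plain and defines no weak switch, then $\A$ is guarded.
\end{prop}

\begin{proof}
We show by induction on arity that each nonempty $R\in[\A]$ is pair-guarded if $\A$ is convex, and root-guarded otherwise. For each circuit $(v,Z)$, the relation $R$ implies the guard whose $\psi$ defines $R[\{v\}\cup Z]$. Let $t\notin R$ satisfy all these guards. It suffices to find a permitted clause that $R$ implies and $t$ violates.

Since $t\notin R$, it satisfies $v>\min Z$ for every circuit. So its injective refinements are in $R$, by Lemma~\ref{stack}. As clauses are open, we may refine $t$ and assume that all its proper refinements are in $R$. Let $E=\ker t$, which has a nontrivial class. If $R[E]=\emptyset$, a negative clause will do, so assume otherwise. To \emph{split} a nontrivial level means to identify it to two variables $x,y$, and each other level to one variable. The resulting relation $R'$ contains both proper refinements of $t$.

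\step{Case 1: $\A$ is not convex.} Let $V$ be the lowest level such that $R[E]$ does not realize $V<G$, where $G=t\up V$. Suppose that $X\ne V$ is a nontrivial level. Split it, and form $S$ from $R'$ as in Lemma~\ref{extract}, with $q=V$ and $P=G$.

If $X$ is below $V$, then $R[E]$ realizes $X<G$ by the choice of $V$. The two refinements show that $S$ holds when $x\ne y$ and $\{x,y\}<\{u,v\}$. If $X$ is above $V$, then $R[E]$ realizes $V<X$ by Lemma~\ref{trigger}(1), and $S$ holds when $x\ne y$ and $\{u,v\}<\{x,y\}$. Either way $S$ is a weak switch. So $V$ is the only nontrivial level. By Lemma~\ref{trigger}(2), $R$ implies the root clause $(V;G)$.

\step{Case 2: $\A$ is convex.} Lemma~\ref{trigger}(2) and its dual give the following.
\begin{quote}
$(*)$ If $X\neq Y$ are levels, $X$ is nontrivial and $R[E]$ realizes $X=Y$, then $R[E]$ realizes the order that $X$ and $Y$ have in $t$.
\end{quote}
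There are levels with $V<U$ in $t$ such that $R[E]$ implies $U\le V$. Choose them with the fewest levels $Y$ for which $R[E]$ implies $U\le Y\le V$.

Suppose that $X\neq U,V$ is a nontrivial level. If $R[E]$ implied $U\le X\le V$, then by $(*)$ one of the pairs $(U,X)$ and $(X,V)$ would be a better choice. So, up to duality, $R[E]$ realizes $V<X$. Split $X$. By convexity and stacking, $R'$ realizes $V<\{U,x,y\}$ together with either order of $x,y$. Lemma~\ref{extract}, with $q=V$ and $P=\{U\}$, now yields a weak switch. Thus all nontrivial levels are among $U,V$, and by $(*)$ the relation $R$ implies the pair clause $(U,V)$.
\end{proof}

\section{Membership in coNP}\label{sec:conp}

\begin{thm}\label{conp}
If $\A$ is tame and preserved by $\lel$, then $\qcsp(\A)$ is in \textup{coNP}.
\end{thm}

We first treat the case $M^+\in[\A]$, and then plain templates.

\subsection{Templates defining $M^+$}\label{sec:Mconp}

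\step{Claim.} If $r\in R^*$ and $R[\ker r]\ne\emptyset$, then $r\in R$. Thus $R$ is the conjunction of $R^*$ and some negative clauses.

\step{Proof of the claim.} Otherwise let $V$ be the lowest level of $r$ such that $R[\ker r]$ does not realize $V<G$, where $G=r\up V$. The relation $R[V]$ does realize this. Identifying the other levels one by one, we find a relation $R_1$ that realizes $V<G$ and a level $X$ such that $R_1[X]$ does not. With new variables $x,y$, put
\[
R'=R_1\wedge\bigwedge_{w\in X}\big(x\le w\wedge M^+(x,y,w)\big),
\]
and form $S$ from $R'$ as in Lemma~\ref{extract}, with $q=V$ and $P=G$.

If $X$ is below $V$ in $r$, then $R'[x=y]$ realizes $x<G$ by the choice of $V$. For $y\ne x<\{u,v\}$, a tuple of $R_1$ with $V<G$, placed entirely above $x$, witnesses $S$. If $X\subseteq G$, we instead place this tuple with $V$ small and $G$ large. This witnesses $S$ whenever $y\ne x$. As $N^-\notin[\A]$, Lemma~\ref{trigger}(1) shows that $R'[x=y]$ realizes $V<x$. In both cases $S$ is a switch, contradicting tameness. \hfill$\dashv$

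\medskip
Let $R_k$ be the suffix relations of an instance $\Phi$, and let $H_k\supseteq R_k$ be those obtained by replacing each relation $R$ by $R^*$. By Lemma~\ref{hull} and Corollary~\ref{mi}, membership in $H_k$ is decidable in polynomial time. By the claim and Lemma~\ref{product}, $H_k\otimes R_k\subseteq R_k$. Fix a polynomial-time strategy for Existential that stays within the $H_k$ when possible, and does so with a fresh value when possible.

This strategy wins whenever $\Phi$ is true. Indeed, suppose that it answers $a\in R_k$ by $c$, and take $(a,c')\in R_{k+1}$ with $c'\ne c$. Then $(a,c)\otimes(a,c')\in R_{k+1}$ has the order type of a fresh extension of $a$. So a fresh value was available and $c$ is fresh. The product therefore has the order type of $(a,c)$, and $(a,c)\in R_{k+1}$. Hence a play lost by this strategy certifies that $\Phi$ is false.

\subsection{Two lemmas on plain templates}

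For the rest of the section, $\A$ is plain.

\begin{lem}\label{local}
Suppose that $R$ realizes each of $q<P\cup\{x,y\}$, $x<P\cup\{y\}$ and $y<P\cup\{x\}$. If $R[x=y]$ realizes $q<x$, then it realizes $q<P\cup\{x\}$. If it realizes $x<P$, then it realizes $q<P$.
\end{lem}

\begin{proof}
By stacking, $R$ realizes $q<x<y<P$ and $q<y<x<P$. So if a conclusion failed, Lemma~\ref{extract}, applied to $P\cup\{x\}$ or to $P$, would yield a switch.
\end{proof}

\begin{lem}\label{forall}
Let $R$ have the variables $W\cup\{y\}$.
\begin{enumerate}
\item Let $a$ be injective on $W$, with $(a,c)\in R$ for all fresh $c$, and let $x\in W$. Suppose that $R[x=y]$ realizes $x<a\up x$, and realizes $w<x$ for each $w$ below $x$ in $a$. Then $(a,a(x))\in R$.
\item If $R$ contains an injective tuple, then every $b\in\forall y\,R$ has an injective refinement in $\forall y\,R$.
\end{enumerate}
\end{lem}

\begin{proof}
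(1) Otherwise, by Lemma~\ref{stack}, there is $q\ne x$ such that $R[x=y]$ does not realize $q<P$, where $P=a\up q$. Form $S$ as in Lemma~\ref{extract}. Suppose that $y\ne x$, and that $u,v$ lie on the side of $x$ where $q$ lies in $a$. We can move $a$, keeping $x$ fixed, so that $u<P$, $q<v$ and $y$ is fresh. So $S(x,y,u,v)$ holds. By hypothesis, $R[x=y]$ realizes $q<x$ or $x<P$, according to the side. Hence $S$ is a switch.

(2) Let $a=b\otimes r$, where $r$ is the restriction to $W$ of an injective tuple of $R$. Then $(a,c)\in R$ for very large and very small $c$, and by Lemma~\ref{stack} for all fresh $c$. We check the hypotheses of (1) for each $x$. By $b$, the relation $R[x=y]$ realizes $x\le a\up x$, and so $x<a\up x$ by Lemma~\ref{trigger}(2). It also realizes $w\le x$ for each $w$ below $x$. If it did not realize $w<x$, then $\A$ would define $N^-$ and hence be convex, and the dual of Lemma~\ref{trigger}(2) would contradict plainness.
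\end{proof}

\subsection{Certificates}

Let $\Phi$ be an instance with matrix $\varphi$ and $n$ variables. By Theorem~\ref{BK}, we can test in polynomial time whether $\varphi$ realizes a conjunction of equalities and inequalities. If $\varphi$ is unsatisfiable, or implies that a universal variable equals an earlier one, then $\Phi$ is false. An existential variable implied to equal an earlier one can be eliminated. Using $\otimes$, we may therefore assume that $\varphi$ has an injective solution.

Replacing a universal variable by an earlier variable preserves truth, so a certificate of falsity may begin with such replacements. It is thus enough to give sound certificates that exist whenever $\Phi$ is \emph{critical}, meaning that it is false but every such replacement makes it true.

Let $m$ be the maximum arity of $\A$. Let $\psi$ be the conjunction of the formulas $v>\min Z$, for all circuits of $\varphi$, and of the following clauses:
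\begin{itemize}
\item[--] if $\A$ is not convex, all root clauses implied by $\varphi$;
\item[--] if $\A$ is convex, all pair clauses $(U,V)$ with $|U|,|V|\le m$ implied by $\varphi$.
\end{itemize}
Let $\Psi$ have the prefix of $\Phi$ and the matrix $\psi$. By Lemma~\ref{strict}, if $\Psi$ is false then so is $\Phi$.

Falsity of $\Psi$ has short certificates. In the convex case, $\Psi$ can be constructed in polynomial time and decided by Theorem~\ref{guarded}. In the other case, $\Psi$ may be large, but consists of root clauses. A play of a level game over $L$ fails $(X;Z)$ exactly when $X\cup Z$ avoids $L$ and all of $X$ has bit $1$. So $w$ is unsafe over $L$ exactly when some clause avoids $L$ and has only $w$ or later universal variables in $X$. By Theorem~\ref{level}, an obstruction together with at most $n$ such clauses is a certificate. Each clause can be checked to belong to $\psi$ in polynomial time.

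Theorem~\ref{conp} now follows from the next lemma.

\begin{lem}\label{critical}
If $\Phi$ is critical, then $\Psi$ is false.
\end{lem}

Let $R_k$ and $H_k$ be the suffix relations of $\Phi$ and $\Psi$; the $H_k$ are open. We show the following for all $k$, and the case $k=0$ is the lemma.
\begin{quote}
$(\alpha)$ Every injective $t\in H_k$ is in $R_k$.
\end{quote}
For $k=n$ this holds by Lemma~\ref{stack}.

Call a nonempty set of variables \emph{admissible} if all its members, except possibly the earliest, are universal. Let $E$ be an equivalence relation on the first $k$ variables, other than equality, with admissible classes. Identifying the classes makes $\Phi$ true. Letting Universal vary his moves in the resulting game gives:
\begin{quote}
(F) $R_k[E]$ is nonempty, and realizes both orders of any two classes whose union is admissible.
\end{quote}

\begin{proof}[Proof of Lemma~\ref{critical} when $\A$ is not convex]
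Recall that $N^-\notin[\A]$. We prove $(\alpha)$ and the following statement together, by downward induction on $k$.
\begin{quote}
$(\beta)$ Let $X$ be an admissible level of $t\in H_k$, all other levels being singletons. Let $L$ and $G$ be the sets of variables below and above $X$. Then $R_k[X]$ realizes $L<X<G$.
\end{quote}
If $x_{k+1}$ is existential, then $t$ has a fresh extension in the open relation $H_{k+1}$, and both statements follow by projection. So let $k=n$, or let $y=x_{k+1}$ be universal. In the latter case, $(\alpha)$ follows from the induction hypothesis and Lemma~\ref{forall}(1).

We prove $(\beta)$ by induction on $|X|$, the case $|X|=1$ being $(\alpha)$. Let $z$ be the latest member of $X$, and put $X'=X\setminus\{z\}$. Moving $z$ slightly up or down in $t$, we see by induction that $R_k[X']$ realizes
\[
L<X'<G\cup\{z\}\qquad\text{and}\qquad L\cup\{z\}<X'<G.
\]
By (F), Lemma~\ref{trigger}(1) and Lemma~\ref{local}, $R_k[X]$ realizes $q<X\cup G$ for each $q\in L$. By stacking, some $b\in R_k[X]$ satisfies $L<X\cup G$, and it suffices to show that $R_k[X]$ realizes $X<G$.

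If $k=n$ and this fails, then $\varphi$ implies the root clause $(X;G)$ by Lemma~\ref{trigger}(2). This contradicts $t\in H_n$.

If $k<n$, let $R$ be $R_{k+1}[X]$ with its implied equalities identified. None of them involves $y$. By Lemma~\ref{forall}(2), we may take $b$ injective on the remaining variables. By $(\beta)$ for $k+1$, the relation $R$ realizes $X<G\cup\{y\}$ and $X=y<G$. Obtain $a$ from $b$ by moving $X$ down to just above $L$. Then $a\up x\subseteq b\up x$ for every $x\ne X$. So by Lemma~\ref{stack}, $(a,c)\in R$ for all fresh $c$. For every $x$, the relation $R[x=y]$ realizes $x<a\up x$. By Lemma~\ref{trigger}(1), it also realizes $w<x$ for each $w$ below $x$ in $a$. Lemma~\ref{forall}(1) gives $a\in R_k[X]$, as required.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{critical} when $\A$ is convex]
Lemma~\ref{local} now takes a self-dual form.
\begin{quote}
$(\dagger)$ Suppose that $R$ realizes both orders of $x,y$ and each of $q<x$, $q<y$, $x<p$, $y<p$, $q<p$. If $R[x=y]$ realizes $q<x$ or $x<p$, then it realizes $q<p$.
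\end{quote}
We prove $(\alpha)$ and the following statement together, by downward induction on $k$.
\begin{quote}
$(\gamma)$ If $t\in H_k$ is constant on each of the admissible sets $U,V$ and satisfies $V<U$, then $R_k[U,V]$ realizes $V<U$.
\end{quote}
Existential steps again follow by projection. At a universal step, $(\alpha)$ follows from the induction hypothesis, (F), convexity and Lemma~\ref{forall}(1).

Suppose that $(\gamma)$ fails for $t$, where $k=n$ or $x_{k+1}$ is universal. Choose a counterexample $U,V$ with $|U|+|V|$ least. Subject to that, minimize the number of variables $p$ such that $R_k[U,V]$ implies $U\le p\le V$. By $(\alpha)$, $|U|+|V|\ge3$.

Let $E_0$ be the equivalence relation that identifies $U$ and identifies $V$. For each $E\subseteq E_0$, the relation $R_k[E]$ realizes both orders of any two classes within $U$, and likewise within $V$. This is (F), or $(\alpha)$ when $E$ is equality; we cite both as (F).

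\step{Claim 1.} If $E\subsetneq E_0$, then $R_k[E]$ realizes $v<u$ for all $u\in U$ and $v\in V$.

Take a minimal $E$ for which this fails, say for $u,v$. By the choice of $U,V$, some nontrivial class contains neither $u$ nor $v$. By duality, let it lie in $U$. Split it into classes $x,y$. By (F) and the minimality of $E$, $(\dagger)$ applies with $q=v$ and $p=u$, a contradiction. \hfill$\dashv$

\step{Claim 2.} $R_k[E_0]$ implies $U<V$, and no variable lies strictly between $U$ and $V$ in the preorder that it implies.

For the first part, split a nontrivial one of $U,V$ and use Claim 1 with Lemma~\ref{trigger}(2) or its dual. For the second, suppose that $R_k[E_0]$ implies $U\le p\le V$ and realizes $U<p$ and $p<V$. By duality, assume that $V<p$ in $t$. By our choice, the pair $\{p\},V$ is not a counterexample, so $R_k[V]$ realizes $V<p$. Identify the members of $U$ one at a time. By (F) and Claim 1, $(\dagger)$ applies at each step with $q=V$. So $R_k[E_0]$ realizes $V<p$, a contradiction. \hfill$\dashv$

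\medskip
By convexity there is $b\in R_k[E_0]$ with only the implied equalities, in which the level containing $V$ is directly above the level containing $U$. Let $a$ arise by exchanging these two levels. Then $a\notin R_k[E_0]$.

Suppose that $k<n$, and put $y=x_{k+1}$. Let $R$ be $R_{k+1}[E_0]$ with its implied equalities identified. By Lemma~\ref{forall}(2), $b$ and $a$ are injective on the variables of $R$ other than $y$. By $(\gamma)$ for $k+1$, each of $R$, $R[U=y]$ and $R[V=y]$ realizes $V<U$. Every other inequality of $a$ holds in $b$, and $b\in\forall y\,R$. By convexity and Lemma~\ref{forall}(1), we get $a\in\forall y\,R$, a contradiction.

So $k=n$. By Claim 2, $\varphi$ implies the pair clause $(U,V)$, which $t$ violates. Hence, up to duality, $|U|>m$.

\step{Claim 3.} $U$ is a level of $b$.

Otherwise $\varphi[E_0]$ implies $w=U$ for some $w\notin U\cup V$. Take $E\subseteq E_0$ minimal such that $\varphi[E]$ implies $w=u$ for some $u\in U$. Since $\varphi$ has an injective solution, $E$ has a nontrivial class.

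Suppose that the class of $u$ is nontrivial, and split it into $x,y$. The resulting relation realizes both orders of $x,y$, and implies neither $w=x$ nor $w=y$. So it realizes both $x<w$ and $y<w$, or both $w<x$ and $w<y$. Then Lemma~\ref{trigger}(2) or its dual contradicts plainness.

So $\{u\}$ is a class, and $E\ne E_0$. Split any nontrivial class into $x,y$. The resulting relation realizes $q<p$ for a suitable naming $\{p,q\}=\{u,w\}$. By (F) and Claims 1 and 2, $\varphi[E]$ realizes both $u<x$ and $x<u$, and hence the same for $w$. By $(\dagger)$ it realizes $q<p$, a contradiction. \hfill$\dashv$

\medskip
Choose a constraint $C$ violated by $a$, and let $U_0$ be the set of its variables in $U$. Then $\emptyset\ne U_0\subsetneq U$. Let $\varphi'$ be $\varphi$ together with a copy of $C$ in which $U_0$ is replaced by one new variable $p$. Under the equalities of $b$, the constraint $C$ implies $U_0\le V$, by convexity and because it separates $b$ from $a$. So, by Claim 3, $\varphi'[E_0]$ implies $p\le V$. Extending $b$ by a value slightly above $U$ shows that it realizes $U<p$.

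Every solution of $\varphi[U_0]$ extends to $\varphi'$ by $p=U_0$. So by Claim 1, $\varphi'[U_0,V]$ realizes $V<p$. Add the other members of $U$ to $U_0$ one at a time, and apply $(\dagger)$ as in Claim 2. It follows that $\varphi'[E_0]$ realizes $V<p$, a contradiction.
\end{proof}

\section{Templates without the order}\label{sec:noorder}

In this section, $\A$ is an arbitrary template. We show that, unless $\A$ is positive, one may assume that it has $<$ or $\ne$. The reduction goes through the relation
\[
K(x,y,z):\quad x=z\ \vee\ (y<x\wedge y<z).
\]

\begin{lem}\label{K}
If $K\in[\A]$, then $\qcsp(\A,<)$ reduces to $\qcsp(\A)$.
\end{lem}

\begin{proof}
Let an instance have the variables $x_1,\dots,x_n$. Prefix it by $\exists c_{n+1}\forall e_n\exists c_n\cdots\forall e_0\exists c_0$, with the constraints $K(c_{i+1},c_i,e_i)$. Either player can ensure that $c_0<\dots<c_{n+1}$, so we may assume this. For $x<c_{n+1}$, the atom $K(x,y,c_{n+1})$ expresses $y<x$. Use this to require $x_i<c_i$ and to replace all occurrences of $<$.

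Replace each $\forall x_i$ by $\forall x_i'\exists x_i$, with the constraint $K(x_i',c_{i-1},x_i)$. If $x_i'\le c_{i-1}$, then $x_i=x_i'$. Otherwise $x_i$ may be any value in $(c_{i-1},c_i)$. The earlier $x_j$ are below $c_{i-1}$, so Universal controls exactly the order type of $x_i$ over them.
\end{proof}

\begin{lem}\label{closed}
Suppose that $\A$ defines neither $<$ nor $\ne$. If it defines $\le$ or $D$, then it is positive.
\end{lem}

\begin{proof}
Let $R\in[\A]$ contain the strictly increasing $n$-tuples, and let $i<n$. We must show that $R$ contains the tuple obtained by merging positions $i$ and $i+1$.

Suppose that ${\le}\in[\A]$. Starting from free variables $x_i\le x_{i+1}$, quantify outwards by $\forall e_j\exists x_j$. Require $x_j\ge\{x_{j-1},e_j\}$ for $j>i+1$, $x_j\le\{x_{j+1},e_j\}$ for $j<i$, and $R(x_1,\dots,x_n)$. Either player can make the new entries strictly increasing. If the merged tuple were missing, this formula would define $<$.

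Suppose that $D\in[\A]$. By~\cite{CM}, a relation is in $[\A]$ exactly when it is preserved by all surjective homomorphisms to $\A$ from the structure of periodic sequences over $\A$. So some such $h$ violates $\ne$. Its restrictions to sequences of a fixed period are polymorphisms of $D$, and these are essentially unary (see~\cite[Chapter 6]{Book}). Hence $f(a)=h(a,a,\dots)$ is a surjective endomorphism, and $f(p)=f(q)$ for some $p<q$.

Call a finite partial map \emph{good} if it preserves all relations in $[\A]$. Good injections on a given number of points permute the finitely many strict order types, so their inverses are good. It is therefore enough to find any good map on $n$ points that identifies exactly the $i$th and the $(i+1)$th.

If $f$ takes infinitely many values both below $p$ and above $q$, a restriction of $f$ will do. In the other cases we show that \emph{rotation}, which moves the least point to the top, is good on any number of points. This suffices. Indeed, $f$ takes infinitely many values on one of the three intervals determined by $p,q$. After rotating, we can put the two points at $p,q$ and the others in that interval.

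If $f$ takes infinitely many values on $(p,q)$, take $B\subseteq(p,q)$ with $f$ injective on $B\cup\{p\}$. As $f(B\cup\{p\})=f(B\cup\{q\})$, the rotation that fixes $B$ and sends $p$ to $q$ is good.

Otherwise, up to duality, all but finitely many values are taken below $p$. By Ramsey's theorem there are arbitrarily large finite sets $B,C<p$, with $B<C$ or $C<B$, such that $f$ is strictly monotone on each and $f(C)<f(p)<f(B)$. If $f$ increases on $B$, it is an inverse rotation on $B\cup\{p\}$. So let $f$ decrease on $B$, which makes reversal good. Passing to subsets where needed, we get a rotation or its inverse as follows.
\begin{itemize}
\item[--] If $C<B$, apply $f$ to $B$ and one point of $C$, and reverse.
\item[--] If $B<C$ and $f$ increases on $C$, apply $f$ to $C$ and one point of $B$.
\item[--] If $f$ decreases on $C$, apply $f$ to $C\cup\{p\}$, and reverse.\qedhere
\end{itemize}
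\end{proof}

\begin{prop}\label{nonpos}
A template that is not positive defines $<$, $\ne$, $K$ or the dual of $K$.
\end{prop}

\begin{proof}
Suppose that $\A$ is not positive and defines neither $<$ nor $\ne$. By Lemma~\ref{closed}, it defines neither $\le$ nor $D$. Every nonempty relation in $[\A]$ contains the constant tuples. Otherwise, identifying the levels of a tuple with the fewest levels and projecting would give $<$ or $\ne$.

Let $R\in[\A]$ be nonempty, not a conjunction of equalities, and of least arity $n$. Then $n\ge3$ and $R$ implies no equality. So its proper projections are full, and each $R[x_i=x_j]$ is a conjunction of equalities.

If all $R[x_i=x_j]$ are full, the intersection of the permuted copies of $R$ is the set of noninjective tuples. This defines $D$ by Theorem~\ref{eq}. So some equality implies another in $R$. Since the projections are full, these two equalities involve all variables, and $n\le4$.

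Suppose that $n=4$, and that $R(x,y,u,v)$ implies $x=y\to u=v$. Then $R[x=u]$ is not full, but has full projections to $(x,y)$ and $(x,v)$. So it is $y=v$. Repeating this argument shows that each equality implies the complementary one. Hence $R$ has an injective tuple. Now $\exists x\exists y\,(R(x,y,u,v)\wedge R(x,y,u,v'))$ has an injective tuple and implies $u=v\to u=v'$, against the choice of $n$. So $n=3$, and we may assume that $R(x,y,z)$ implies $x=y\to y=z$.

\step{Case 1: a second identification is not full.} After renaming, $R$ implies $x=y\leftrightarrow y=z$, and it has an injective tuple. For fixed $y$, let $\sim_y$ be the transitive closure of the relation $\exists z\,(R(x,y,z)\wedge R(x',y,z))$ between $x$ and $x'$. This is an equivalence relation with $\{y\}$ as a class. It is defined by finitely many compositions, as there are only finitely many ternary temporal relations.

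Moving $x$ slightly in an injective tuple shows that one side of $y$ lies within a class. If both sides do, then $\forall z\exists u\,(u\sim_yx\wedge y\sim_uz)$ defines $x\ne y$. So only one does. By invariance under the automorphisms fixing $y$, all other classes are singletons. Then $x\sim_yz$ is $K$ or its dual.

\step{Case 2: $R$ contains all tuples with $z\in\{x,y\}$.} Replace $R$ by $R(x,y,z)\wedge R(y,x,z)$. For $x\ne y$, the permitted values of $z$ are $x$, $y$ and some of the three open intervals that they determine. If at most one interval is permitted, then
\[
\exists w\,(R(x,y,z)\wedge R(x,y,w)\wedge R(z,w,x)\wedge R(z,w,y))
\]
defines $z\in\{x,y\}$, because its matrix holds exactly when $\{z,w\}=\{x,y\}$. This would give $D$. So $R$ contains at least four of the six strict orders. Then $R(x,y,z)\wedge R(z,y,x)$ has an injective tuple and falls under Case 1.
\end{proof}

\section{Classification theorem}

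\begin{thm}[Main]\label{main}
Let $\A$ be a temporal template. The first of the following cases that applies gives the complexity of $\qcsp(\A)$.
\begin{enumerate}
\item If $\A$ or its dual is guarded or is preserved by $\min$, $\mi$ or $\mx$, then $\qcsp(\A)$ is in \textup P.
\item If $\A$ is a positive equality template, then $\qcsp(\A)$ is \textup{NP}-complete.
\item If $\A$ is tame and is preserved by $\lel$ or its dual, then $\qcsp(\A)$ is \textup{coNP}-complete.
\item Otherwise $\qcsp(\A)$ is \textup{PSPACE}-complete.
\end{enumerate}
\end{thm}

\begin{proof}
Case (1) is Corollary~\ref{mi} together with Theorem~\ref{guarded}, so assume that it does not apply. Negative equality templates are guarded, so Theorem~\ref{eq} settles all equality templates, including case (2). The upper bound in (3) is Theorem~\ref{conp}, applied to $(\A,<)$. It remains to prove the lower bounds when $\A$ is not an equality template. By Theorem~\ref{pos}, we may assume that $\A$ is not positive.

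By Proposition~\ref{nonpos} and Lemma~\ref{K}, we can add $<$ or $\ne$ to $\A$ without changing its complexity or $[(\A,<)]$. The expanded template is still not in case (1), and has no constant polymorphism. By Theorem~\ref{BK} and Proposition~\ref{six}, either $\qcsp(\A)$ is PSPACE-hard or, up to duality, $\A$ is preserved by ll. Assume the latter.

As $\A$ is not an equality template, some relation in $[\A]$ contains some but not all injective tuples, and so has a circuit. By Lemma~\ref{circuit}(3), $\A$ defines $\le$ or $<$. It therefore defines $<$.

If $\A$ is not tame, then $\qcsp(\A)$ is PSPACE-hard by Proposition~\ref{switch}, Theorem~\ref{eq}, or Proposition~\ref{Mhard}(2) and its dual. If $\A$ is tame, then up to duality it defines $M^+$ or is plain. In the first case, $\A$ is not preserved by pp, since otherwise it would be preserved by mi by Lemma~\ref{hull}. So Proposition~\ref{Mhard}(1) gives coNP-hardness. In the second case, $\A$ is not guarded, so it defines a weak switch by Proposition~\ref{structure}. Then Proposition~\ref{switch} gives coNP-hardness.
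\end{proof}

\section{Discussion}

Small changes to a template move it across the classification. The QCSP of $M^+$ is in P~\cite{RSW}, and by Corollary~\ref{mi} it stays there when $<$, $\ne$ and $x>\min(y,z)$ are added. Adding $x\ne y\vee u\ne v$ makes it coNP-complete, by Proposition~\ref{Mhard}(1) and the strategy of Section~\ref{sec:Mconp}. Adding $N^-$ makes it PSPACE-complete.

Three questions remain.

\medskip\noindent$\bullet$
Cases (1) and (2) of Theorem~\ref{main} can be recognized effectively, since there are finitely many temporal relations of each arity. Tameness refers to positive Horn definability, and we have not shown that it is decidable. Is it?

\medskip\noindent$\bullet$
For equality templates, the complexity under bounded quantifier alternation is classified in~\cite{ZMW}. What is the corresponding classification for temporal templates?

\medskip\noindent$\bullet$
Do the same four complexities exhaust the QCSPs of structures definable in the random graph?

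\begin{thebibliography}{99}
\bibitem{Book} M.~Bodirsky. \emph{Complexity of Infinite-Domain Constraint Satisfaction}. Cambridge University Press, 2021.
\bibitem{BC} M.~Bodirsky and H.~Chen. Quantified equality constraints. \emph{SIAM Journal on Computing}, 39(8):3682--3699, 2010.
\bibitem{BCW} M.~Bodirsky, H.~Chen and M.~Wrona. Tractability of quantified temporal constraints to the max. \emph{International Journal of Algebra and Computation}, 24(8), 2014.
\bibitem{BK} M.~Bodirsky and J.~K\'ara. The complexity of temporal constraint satisfaction problems. \emph{Journal of the ACM}, 57(2), 2010.
\bibitem{BK2} M.~Bodirsky and J.~K\'ara. A fast algorithm and Datalog inexpressibility for temporal reasoning. \emph{ACM Transactions on Computational Logic}, 11(3), 2010.
\bibitem{CW1} W.~Charatonik and M.~Wrona. Quantified positive temporal constraints. In \emph{Proceedings of CSL}, 2008.
\bibitem{CW2} W.~Charatonik and M.~Wrona. Tractable quantified constraint satisfaction problems over positive temporal templates. In \emph{Proceedings of LPAR}, 2008.
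\bibitem{Chen} H.~Chen. A rendezvous of logic, complexity, and algebra. \emph{ACM Computing Surveys}, 42(1), 2009.
\bibitem{CM} H.~Chen and M.~M\"uller. An algebraic preservation theorem for $\aleph_0$-categorical quantified constraint satisfaction. \emph{Logical Methods in Computer Science}, 9(1:15), 2013.
\bibitem{ChW} H.~Chen and M.~Wrona. Guarded Ord-Horn: a tractable fragment of quantified constraint satisfaction. In \emph{Proceedings of TIME}, 2012.
\bibitem{RSW} J.~Rydval, \v Z.~Semani\v sinov\'a and M.~Wrona. Identifying tractable quantified temporal constraints within Ord-Horn. In \emph{Proceedings of ICALP}, article 151, 2024.
\bibitem{W} M.~Wrona. Tractability frontier for dually-closed temporal quantified constraint satisfaction problems. arXiv:2109.02721, 2021.
\bibitem{Z} D.~Zhuk. $\Pi_2^P$ vs PSpace dichotomy for the quantified constraint satisfaction problem. In \emph{Proceedings of FOCS}, 2024.
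\bibitem{ZMW} D.~Zhuk, B.~Martin and M.~Wrona. The complete classification for quantified equality constraints. In \emph{Proceedings of SODA}, 2023.
\end{thebibliography}

\end{document}
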